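\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,geometry}
\numberwithin{equation}{section}
\newcommand{\Di}{\mathbb D}\newcommand{\T}{\mathbb T}\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}\newcommand{\Co}{\mathbb C}\newcommand{\M}{\mathfrak M}
\newcommand{\jt}{\mathfrak j}\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}\newcommand{\im}{\operatorname{Im}}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem*{Qu}{Question}
\begin{document}

\title[Projective Freeness in Several Variables]{Projective Freeness and the Maximal Ideal Space of $H^\infty$ on Bounded Domains in $\Co^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\ge2$ we construct a bounded contractible domain of holomorphy $\Omega\subset\Co^n$ such that all finitely generated projective $H^\infty(\Omega)$-modules are free. We derive this from a description of the maximal ideal space of $H^\infty(\Omega)$: it has covering dimension $2n$, its \v{C}ech cohomology vanishes above degree one, and $\Omega$ is dense in it. Consequently, every rectangular matrix over $H^\infty(\Omega)$ whose maximal minors satisfy the corona condition can be completed to an invertible one.
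\end{abstract}
\maketitle

\section{Formulation of the Main Results}
\subsection{}
For a complex manifold $X$, write $H^\infty(X)$ for the algebra of bounded holomorphic functions and $\M(H^\infty(X))$ for its maximal ideal space. We consider three related questions. The first is the {\em corona problem}: is $X$ dense in $\M(H^\infty(X))$? Equivalently, do functions $f_1,\dots,f_m$ satisfying the {\em corona condition} $\inf_X\sum|f_j|>0$ always generate the unit ideal? The second asks whether $H^\infty(X)$ is {\em projective free}, that is, whether its finitely generated projective modules are all free. The third asks for the dimension and cohomology of $\M(H^\infty(X))$.

For the unit disk $\Di$, Carleson \cite{C} solved the corona problem, and Su\'arez \cite{S} showed that the maximal ideal space has dimension $2$ and trivial second cohomology. Tolokonnikov \cite{To} proved matrix completion theorems, and Brudnyi and Sasane \cite{BS} proved projective freeness for a class of Riemann surfaces that includes $\Di$. Brudnyi \cite{Br} extended Su\'arez's theorem, and with it projective freeness, to a wide class of the infinitely connected domains of Behrens \cite{Be}.

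In several variables there are positive results for smaller algebras, see, e.g., \cite{CSW}. For $H^\infty$ itself the evidence has been negative. Sibony \cite{Si} found smoothly bounded pseudoconvex domains with a corona. Pan, Wang and Yu \cite{PWY} recently gave counterexamples on the ball, the polydisk and every bounded $C^2$ domain in $\Co^n$, $n\ge2$.\footnote{The preprint \cite{P} asserts the opposite for the ball and the polydisk. Our proofs use neither work.} Krantz \cite{K} recorded that no domain in $\Co^n$, $n\ge 2$, was known for which even the first question has a positive answer.

\subsection{}
Our aim is to obtain the theorems of Su\'arez and Brudnyi on bounded domains of arbitrary dimension. Below, $\dim$ is covering dimension and $H^j$ is \v{C}ech cohomology.

\begin{Th}\label{main}
For every $n\ge2$ there is a bounded contractible Runge domain of holomorphy $\Omega\subset\Co^n$ such that
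\begin{itemize}
\item[(a)] $\dim\M(H^\infty(\Omega))=2n$;
\item[(b)] $H^j(\M(H^\infty(\Omega)),\Z)=0$ for all $j\ge2$;
\item[(c)] $\Omega$ is dense in $\M(H^\infty(\Omega))$.
\end{itemize}
\end{Th}

\begin{Cor}\label{cor}
The algebra $H^\infty(\Omega)$ is projective free and has Bass stable rank at most $n+1$. Every $k\times l$ matrix over $H^\infty(\Omega)$, $k<l$, whose $k$-minors satisfy the corona condition consists of the first $k$ rows of a matrix in $SL_l(H^\infty(\Omega))$.
\end{Cor}

The reason is that the complicated part of the maximal ideal space is no larger in dimension than for the disk. Let $\Pi:\M(H^\infty(\Omega))\to\Co^n$ be the Gelfand transform of the coordinate functions.

\begin{Th}\label{str}
For the domain of Theorem \ref{main} there is a set $S\subset\partial\Omega$, homeomorphic to the product of a circle and a Cantor set, such that, with $Y:=\Pi^{-1}(S)$,
\begin{itemize}
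\item[(a)] $\Pi$ maps the complement of $Y$ homeomorphically onto $\bar\Omega\setminus S$;
\item[(b)] $Y$ lies in the closure of $\Omega$;
\item[(c)] $\dim Y\le2$.
\end{itemize}
\end{Th}

We construct $\Omega$ by a quadratic iteration in the spirit of Wermer \cite{W} and Forn\ae ss \cite{F}. The iteration is weighted so that $H^\infty(\Omega)$ becomes a small perturbation of an algebra of functions on a tree of tangent disks. A similar use of $H^\infty(\Di\times\N)$ as a model occurs in \cite{Be,Br}.

Section 2 solves a B\'ezout problem and an interpolation problem on the tree. It borrows the pseudoconcave tubes of Berndtsson and Ransford \cite{BR}, the stopping times of Varopoulos \cite{V}, and cut-off functions of Havin type \cite{H}. The domain is built in Section 3. In Section 4 we obtain a criterion for continuity on $Y$, analogous to that of Bishop \cite{Bi} for the disk, and apply it to a smoothed play operator from the theory of hysteresis \cite{KP}.

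We claim no regularity of $\partial\Omega$, and leave the following open.
\begin{Qu}
Is $H^\infty(\Omega)$ projective free for some bounded domain $\Omega\subset\Co^n$, $n\ge2$, with H\"older boundary?
\end{Qu}

From now on the dimension is denoted by $d+1$, and $n$ is a free index. We write $\T=\partial\Di$, $H^\infty=H^\infty(\Di)$ and $x\cdot y=\sum x_jy_j$. The variable in $\Di$ is $w$, and $f\equiv g\ (w^N)$ means that $f-g$ vanishes to order at least $N$ at $0$.

\section{Subalgebras of $H^\infty(\Di\times\N)$}
Let $\mathscr F$ be the set of finite subsets of $\N=\{1,2,\dots\}$, and let $[k]=\{1,\dots,k\}$. For nonempty $I\in\mathscr F$ put $I'=I\setminus\{\max I\}$. Given positive integers $N_k$, set
\[
N_I=\sum_{k\in I}N_k,\qquad L_k=N_{[k]}.
\]
For $n\ge0$, let $\mathcal B_n$ be the algebra, with the supremum norm, of bounded families $f=(f_I)$ in $H^\infty$, indexed by the sets $I\in\mathscr F$ disjoint from $[n]$, such that
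\[
f_I\equiv f_{I'}\ (w^{N_I})\qquad(I\ne\emptyset).
\]
We refer to the indices $I$ as {\em sheets}. A {\em $\delta$-labelling} for $f\in\mathcal B_n^m$ is a $\{0,1\}$-valued function $\ell$ on $\{(I,w):|f_I(w)|<\delta\}$, continuous in $w$, such that $\ell(I,w)=\ell(I',w)$ whenever both sides are defined and $|w|^{N_I}<\delta$.

\begin{Th}\label{tree}
There is a function $\Gamma:\N^2\to\N$ with the following property. Suppose $N_{k+1}\ge\Gamma(k,L_k)$ for all $k\ge1$. Then for all $m\in\N$ and $\delta>0$ there are $n_0$ and $C$ such that, for $n\ge n_0$ and $f\in\mathcal B_n^m$ with $\|f\|\le1$:
\begin{itemize}
\item[(a)] if $|f|\ge\delta$ everywhere, there is $v\in\mathcal B_n^m$ with $\|v\|\le C$ and $\|f\cdot v-1\|\le\frac14$;
\item[(b)] for every $\delta$-labelling $\ell$ there is $v\in\mathcal B_n$ with $|v-\ell|\le C|f|+\frac14$ on $\{|f|<\delta\}$.
\end{itemize}
\end{Th}

\subsection{Auxiliary Results}
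We start with two sheets.

\begin{Lm}\label{two}
There is $M=M(m,\delta)>\max(1,1/\delta)$ such that the following holds whenever $f_0,f_1\in(H^\infty)^m$, $\|f_i\|\le1$ and $f_0\equiv f_1\ (w^N)$.
\begin{itemize}
\item[(a)] If $|f_i|\ge\delta$, there are holomorphic $g_0\equiv g_1\ (w^N)$, bounded by $M$, with $f_i\cdot g_i=1$.
\item[(b)] Let $\ell_i:\{|f_i|<\delta\}\to\{0,1\}$ be continuous, and equal where both are defined and $|w|^N<\delta$. Then there are holomorphic $(g_0,b_0)\equiv(g_1,b_1)\ (w^N)$, with values in $\Co\times\Co^m$ and bounded by $M$, such that $g_i(1-g_i)=f_i\cdot b_i$, and $|g_i-\ell_i|<\frac12$ where $|f_i|\le1/M$.
\end{itemize}
\end{Lm}
\begin{proof}
(a) Carleson's theorem gives $g_0,g$, bounded in terms of $m$ and $\delta$, with $f_0\cdot g_0=f_1\cdot g=1$. Take $g_1=g_0+(g_0\cdot(f_0-f_1))g$.

(b) For a single pair $(f,\ell)$ there is $u\in H^\infty$ with $\|u\|\le C$ and $|u-\ell|\le C|f|$, where $C=C(m,\delta)$. To see this, we may assume by normal families that $f$ is holomorphic near $\bar\Di$. Let $\chi=\ell\,\chi_0(|f|)$, where $\chi_0$ is smooth, equals $1$ on $[0,\delta/4]$ and vanishes on $[\delta/2,\infty)$. Then $G=\bar f|f|^{-2}\bar\partial\chi$ satisfies $|G|^2+|\partial G|\le C|f'|^2$. Hence $(|G|^2+|\partial G|)\log(1/|w|)\,dA$ is a Carleson measure. Under this condition Wolff's theorem \cite[Ch.\,VIII, Thm.\,1.2]{Ga} gives a smooth $B$, continuous on $\bar\Di$, with $\bar\partial B=G$ and $|B|\le C$ on $\T$. Since $|\Delta B|\le C\Delta|f|^2$, the maximum principle gives $|B|\le C$ in $\Di$. Take $u=\chi-f\cdot B$.

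Suppose now that no $M$ works, and take a sequence of counterexamples with $M\to\infty$. Regard $f_i$, $u_i$ and $W=w^N$ as defined over $H=H^\infty(\Di\times\N)$. By Carleson's theorem, $\Di\times\N$ is dense in $\M(H)$. Let
\[
\mathcal C=\{(h_0,h_1)\in H\oplus H:\ h_1-h_0\in WH\}.
\]
This Banach algebra is generated over $H$ by $e=(0,W)$, and $e^2=We$. So $\M(\mathcal C)$ consists of two copies of $\M(H)$ glued along $\{W=0\}$. By the hypothesis on the labels, $u=(u_0,u_1)$ defines a continuous $\{0,1\}$-valued function on the zero set $V\subset\M(\mathcal C)$ of $f=(f_0,f_1)\in\mathcal C^m$.

Apply the Shilov idempotent theorem to the quotient of $\mathcal C$ by the closed ideal generated by $f$. We obtain $g\in\mathcal C$ with $g=u$ on $V$ and $g(1-g)=f\cdot b+s$, where $b\in\mathcal C^m$ and $\|s\|<\frac18$. Then $\tilde g=\frac12+(g-\frac12)(1-4s)^{-1/2}$ equals $u$ on $V$, and $\tilde g(1-\tilde g)=f\cdot b/(1-4s)$. By compactness, $|\tilde g-u|<\frac14$ where $|f|$ is small. Thus a single $M$ works for the whole sequence, a contradiction.
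\end{proof}

Iterating Lemma \ref{two} would lose a constant factor at each branching. To avoid this, we confine a solution, together with a formal derivative of it with respect to $f$, to an invariant family of convex sets.

Let $\mathcal D=\Co\oplus\Co^m$ be the algebra of $1$-jets, with $(\lambda,p)(\lambda',p')=(\lambda\lambda',\lambda p'+\lambda'p)$. For holomorphic $u$ write $\jt u=(u,\nabla u)$. Let $\mathbf x,\mathbf y\in\mathcal D^m$ be the jets of the coordinate functions at the points $x,y\in\Co^m$. A holomorphic $\mathcal D$-valued map $\mathbf V=(V,P)$ {\em extends $\mathbf v$ at $x$} if $\mathbf V(x)=\jt V(x)=\mathbf v$. This notion is compatible with sums and products.

\begin{Lm}\label{jet}
There are $c>0$ and norms $\|\cdot\|_x$ on $\mathcal D$, $|x|\le1$, uniformly equivalent to the Euclidean norm, with the following property. Each $\mathbf v\in\mathcal D$ has an entire extension $\mathbf V$ at $x$, bounded on each fixed ball by a constant times $|\mathbf v|$, such that
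\[
\|\mathbf V(y)\|_y\le(1-c|y-x|^2)\|\mathbf v\|_x,\qquad|y|\le1.
\]
\end{Lm}
\begin{proof}
Put $Q_x(\lambda,p)=(|\lambda|^2+\frac23|p-\lambda\bar x|^2)e^{-|x|^2}$. For $\mathbf v=(\lambda,p)$ let $Lh=-\frac12\bar\lambda(p\cdot h)p/|p|^2$, with $L=0$ if $p=0$. Set
\[
V=\lambda+p\cdot h+\tfrac23h\cdot Lh,\qquad P=p+Lh.
\]
Up to $O(|h|^3|\mathbf v|^2)$,
\begin{align*}
|V|^2&=|\lambda|^2+2\re(\bar\lambda\,p\cdot h)+|p\cdot h|^2+\tfrac43\re(\bar\lambda\,h\cdot Lh),\\
|P-V\bar h|^2&=|p|^2-3\re(\bar\lambda\,p\cdot h)-2|p\cdot h|^2-2\re(\bar\lambda\,h\cdot Lh)+|Lh|^2+|\lambda|^2|h|^2.
\end{align*}
Since $|Lh|\le\frac12|\lambda||h|$, we get $Q_h(V,P)\le(1-\frac17|h|^2)Q_0(\mathbf v)$ for $|h|\le2\tau$, where $\tau>0$ is a constant. For $E(y)=e^{\bar x\cdot y-|x|^2/2}$ we have $Q_y(\jt E(y)\mathbf u)=Q_{y-x}(\mathbf u)$. So multiplication by $\jt E$ transfers the estimate from $0$ to any base point $x$. Finally, rescale by setting $\|(\lambda,p)\|_x^2=Q_{\tau x}(\lambda,p/\tau)$.
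\end{proof}

For matrices over $\mathcal D$, $\|\cdot\|_x$ denotes the maximum over the entries. We treat two cases together:
\begin{align*}
\text{(a)}\quad&X=\{(x,g):|x|\le1,\ |g|\le M,\ x\cdot g=1\},&&\mathbf G=\bigl((g_j,-g_jg)\bigr)_{j=1}^m;\\
\text{(b)}\quad&X=\{(x,g,b):|x|\le1,\ |g|,|b|\le M,\ g(1-g)=x\cdot b\},&&\mathbf G=(g,(1-2g)b).
\end{align*}
Thus $\mathbf G$ is a polynomial map into $\mathcal D^l$, with $l=m$ or $l=1$. On $X$ we have, respectively,
\begin{equation}\label{G}
\mathbf G\cdot\mathbf x=1,\qquad\mathbf G(1-\mathbf G)=\mathbf b\cdot\mathbf x,\quad\text{where }\mathbf b_j=(b_j,-4b_jb).
\end{equation}
Let $r_0=1/(200M)$. In case (b), if $\xi=(x,g,b)\in X$ and $|x|\le2r_0$, then $g$ is within $2M|x|$ of a unique $\ell(\xi)\in\{0,1\}$.

\begin{Lm}\label{tube}
There are a constant $C$ and nonempty convex sets $\mathcal K_\xi\subset\mathcal D^l$, $\xi\in X$, such that:
\begin{itemize}
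\item[(1)] $\mathcal K_\xi$ depends only on $x$ and, when it is defined, on $\ell(\xi)$.
\item[(2)] If $(v,p)\in\mathcal K_\xi$, then $x\cdot v=1$ in case (a), and $|v-\ell(\xi)|\le C|x|$ in case (b) when $\ell(\xi)$ is defined.
\item[(3)] For each $\mathbf v=(v,p)\in\mathcal K_\xi$ there is a holomorphic map $\mathbf V=(V,P)$ on $\{|\xi'|<10M\}$, bounded by $C$, with $\mathbf V(\xi)=\mathbf v$, $dV(\xi)=p\,dx$, and
\[
\theta\mathbf V(\xi')+(1-\theta)\mathbf G(\xi')\in\mathcal K_{\xi'}\quad\text{for all }\xi'\in X\text{ and all }\theta\in\Co\text{ with }|1-\theta|\le3(1-|\theta|).
\]
\end{itemize}
\end{Lm}
\begin{proof}
We shall choose constants $r\le r_0/2$, $\kappa$ and $R$, in this order. Put
\[
W_a(y)=\bar a/(\bar a\cdot y),\qquad E_a(y)=e^{\kappa(\bar a\cdot y-|a|^2/2)}.
\]
A {\em chart} $\lambda$ has a centre $a$, $|a|\le1$, a function $V_\lambda$, and a domain $X_\lambda=\{\xi\in X:|x-a|\le r\}$. In case (a) we require $|a|\ge1/M$ and take $V_\lambda=W_a$. In case (b), $V_\lambda$ is either of the constants $0,1$, and if $|a|<r_0$ we add the condition $\ell(\xi)=V_\lambda$ to the definition of $X_\lambda$. Every $\xi\in X$ lies in a chart centred at $x$.

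Let $\mathcal K_\xi$ be the convex hull of the elements
\begin{equation}\label{K}
\jt V_\lambda(x)+\jt E_a(x)\,\mathbf S\mathbf x,\qquad\xi\in X_\lambda,\quad\|\mathbf S\|_x\le R.
\end{equation}
Here and below $\mathbf S,\mathbf T$ are $l\times m$ matrices over $\mathcal D$, antisymmetric in case (a). Properties (1) and (2) are immediate; note that if $|x|<r_0/2$, only charts with $|a|<r_0$ occur. By convexity, it suffices to prove (3) for $\mathbf v$ of the form \eqref{K}.

Write $\xi'=(y,g')$ or $(y,g',b')$. If $|a|\ge r_0$, put $\phi=\bar a\cdot y/\bar a\cdot x$. If $|a|<r_0$, we may assume by symmetry that $V_\lambda=1$, and we put $\phi=2g'/(1+\sqrt{1-4x\cdot b'})$. The following hold with constants depending only on $m$ and $M$.
\begin{itemize}
\item[(i)] $\phi$ and $\phi^2\jt V_\lambda$ are holomorphic and bounded on $\{|\xi'|<10M\}$.
\item[(ii)] $|\phi-1|\le C|y-x|$ on $X_\lambda$, and $|\phi|\le\frac1{25}$ at the points of $X\setminus X_\lambda$ with $|y-a|\le r$.
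\item[(iii)] On $X$ we have $\phi^2(\jt V_\lambda-\mathbf G)=\mathbf T\mathbf y$ with $|\mathbf T|\le C$.
\end{itemize}
For (ii) with $|a|<r_0$, note that $2g'=1+\sqrt{1-4y\cdot b'}$ on $X_\lambda$, while $|g'|\le\frac1{50}$ at the other points in question. For (iii) use \eqref{G}. If $|a|\ge r_0$, let $\mathbf U=\phi^2\jt W_a$, so that $\mathbf U\cdot\mathbf y=\phi^2$. Take $\mathbf T=\mathbf U\mathbf G^t-\mathbf G\mathbf U^t$ in case (a), and $\mathbf T=(V_\lambda-\mathbf G)\mathbf U^t$ in case (b). If $|a|<r_0$, take $\mathbf T=(\phi/g')^2\,(g',(2g'-1)b')\,\mathbf b^t$. In particular, (iii) at $\xi'=\xi$ shows that $\jt V_\lambda-\mathbf G$ has the form $\mathbf T\mathbf x$, $|\mathbf T|\le C$, at every point of every chart.

Put $\Theta=1-(1-\phi^2)^3$. Extend $\mathbf S$ at $x$ by Lemma \ref{jet}, preserving antisymmetry, and define
\[
\mathbf V=\mathbf G+\Theta\bigl(\jt V_\lambda+\jt E_a\,\mathbf S(y)\mathbf y-\mathbf G\bigr).
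\]
Since $\phi^2$ divides $\Theta$, this map is holomorphic and bounded. Since $1-\Theta$ vanishes to third order at $\xi$, it has the required value and derivative there.

Choose $r$ so small that $|1-\Theta|\le\frac c2|y-x|^2$ on $X_\lambda$. The jet of $E_a/E_y$ at $y$ is $O((1+\kappa)e^{-\kappa|y-a|^2/2})$. Choose $\kappa$ so large that, for $\xi'\in X$ with $|y-a|>r$, multiplication by $\Theta$ times this jet has $\|\cdot\|_y$-norm at most $\frac12$. The constant $C_1$ below depends on $\kappa$ but not on $R$.

Let $\mathbf u=\theta\mathbf V(\xi')+(1-\theta)\mathbf G(\xi')$. If $\xi'\in X_\lambda$, then
\[
\mathbf u-\jt V_\lambda=\theta\Theta\,\jt E_a\,\mathbf S(y)\mathbf y+(1-\theta\Theta)(\mathbf G-\jt V_\lambda)=\jt E_a\,\mathbf S'\mathbf y,
\]
where
\[
\|\mathbf S'\|_y\le|\theta|\bigl(R-\tfrac c2(R-C_1)|y-x|^2\bigr)+C_1|1-\theta|.
\]
If $\xi'\notin X_\lambda$, take a chart $\lambda'$ containing $\xi'$, with centre $a'=y$ if $|y-a|>r$, and $a'=a$ otherwise. In the latter case $|\Theta|\le\frac12$ by (ii). In both cases,
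\[
\mathbf u-\jt V_{\lambda'}=\theta\Theta\,\jt E_a\,\mathbf S(y)\mathbf y+\theta\Theta(\jt V_\lambda-\mathbf G)+(\mathbf G-\jt V_{\lambda'})=\jt E_{a'}\,\mathbf S'\mathbf y
\]
with $\|\mathbf S'\|_y\le R/2+C_1$. For $R=3C_1$ both bounds are at most $R$.
\end{proof}

For $0\le t\le1$ put $\mathcal K_\xi(t)=\mathcal K_\xi+\{\mathbf e:\|\mathbf e\|_x\le t\}$. By Lemma \ref{jet}, these sets also satisfy (3), uniformly in $t$. A {\em $t$-section} over a map $\xi:\Di\to X$ is a holomorphic map $\mathbf v=(v,p)$ with $\mathbf v(w)\in\mathcal K_{\xi(w)}(t)$ for all $w\in\Di$.

\begin{Lm}\label{step}
For each $\eps>0$ there is $N^*(\eps)$ with the following property. Let $\xi_0,\xi_1:\Di\to X$ be holomorphic, with $\xi_0\equiv\xi_1\ (w^N)$ and $N\ge N^*(\eps)$. Let $\mathbf v$ be a $t$-section over $\xi_0$, where $t+\eps\le1$. Then there are $(t+\eps)$-sections $\mathbf v_i$ over $\xi_i$ such that $v_0\equiv v_1\ (w^N)$ and $|v_0-v|\le\eps$ for $|w|\le\frac12$.
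\end{Lm}
\begin{proof}
Let $\eta>0$ be small. All constants depend only on $X$.

{\em Choice of a scale.} For $q\in\N$ let $\zeta_j$ be the $(q+1)$-th roots of unity. Let $\psi_j(\zeta)$ be the Fej\'er kernel of degree $q$ at $\zeta\bar\zeta_j$, divided by $q+1$. These Laurent polynomials form a partition of unity on $\T$. Given $\rho<1$, choose $q\ge1/(1-\rho)$ and then $D=D(\rho)>q$ so that
\begin{equation}\label{qD}
\sum_j\psi_j(\zeta)|\zeta-\zeta_j|\le\eta(1-\rho)\ \text{ on }\T,\qquad(1-\eta/q)^{D-q}\le\eta.
\end{equation}
Put $\tilde\xi(w)=\xi_0(\rho w)$, $h_i=\xi_i-\tilde\xi$, and $\tilde{\mathbf v}=(\tilde v,\tilde p)=\mathbf v(\rho w)$. Let $h^*$ be the Taylor polynomial of $h_0$ of degree $<D$.

We can choose $\rho\ge1-\eta$ so that $\|h^*\|_{L^2(\T)}\le\eta$, with $D$ bounded in terms of $\eta$ alone. Indeed, take an integer $n_0\ge C/\eta$ and put $n_{s+1}=D(1-n_s^{-2})$. For some $s\le C\eta^{-2}$, the Taylor coefficients of $\xi_0$ with indices in $[n_s,n_{s+1})$ have $\ell^2$-norm at most $\eta/2$. Take $\rho=1-n_s^{-2}$, and note that $1-\rho^j\le1/n_s$ for $j<n_s$. Let $N^*$ be the resulting bound for $D$.

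{\em A cut-off function.} Let $\Psi$ be the Herglotz integral of $\eta+|h^*|^2/\eta$, and put $\theta=1/(1+\sqrt\Psi)$. Then $0<\Psi(0)\le2\eta$, $|h^*|^2\le\eta\re\Psi$ in $\Di$, and $|\arg\sqrt\Psi|\le\pi/4$. Hence in $\Di$
\[
|\theta h^*|\le\sqrt\eta,\qquad|1-\theta^2|\le3(1-|\theta^2|),
\]
and $|1-\theta|\le C\sqrt\eta$ for $|w|\le\frac12$. The functions $e_i=\theta(h_i-h^*)$ are divisible by $w^D$, are congruent modulo $w^N$, and satisfy $|e_i-\theta h_i|\le\sqrt\eta$.

{\em The sections.} For $\zeta\in\bar\Di$ let $\mathbf V_\zeta$ be the map given by (3) for $\tilde{\mathbf v}(\zeta)\in\mathcal K_{\tilde\xi(\zeta)}(t)$. By Taylor's formula,
\[
\mathbf V_\zeta(\tilde\xi(\zeta)+h)=\bigl(\tilde v(\zeta)+\tilde p(\zeta)h+A_\zeta(h)[h,h],\ \tilde p(\zeta)+B_\zeta(h)[h]\bigr).
\]
Here $\tilde p$ acts on the $x$-component of $h$. The bilinear maps $A_\zeta(h)$ and the linear maps $B_\zeta(h)$ are holomorphic and uniformly bounded for $|h|\le7M$. Put $A(w,h)=\sum\psi_j(w)A_{\zeta_j}(h)$ and define $B(w,h)$ likewise. Then $w^qA$ and $w^qB$ are polynomials in $w$ of degree at most $2q$, bounded by $C$ on $\bar\Di$. Set
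\[
\mathbf v_i=(1-\theta^2)\mathbf G(\xi_i)+\bigl(\theta^2(\tilde v+\tilde ph_i)+A(w,h_i)[e_i,e_i],\ \theta^2\tilde p+\theta B(w,h_i)[e_i]\bigr).
\]
These maps are holomorphic, because one factor $e_i$ cancels the pole at $0$. The difference $A(w,h_1)[e_1,e_1]-A(w,h_0)[e_0,e_0]$ is a sum of terms each containing a factor $e_i$ and, in addition, a factor $h_1-h_0$ or $e_1-e_0$. Hence $v_0\equiv v_1\ (w^N)$.

Let $1-|w|\le\eta/q$ and $\zeta=w/|w|$. By Bernstein's inequality, $A$ and $B$ change by $O(\eta)$ between $w$ and $\zeta$. The maps $\tilde\xi$ and $\tilde{\mathbf v}$ are $C/(1-\rho)$-Lipschitz. So \eqref{qD} gives
\[
\mathbf v_i(w)=(1-\theta^2)\mathbf G(\xi_i(w))+\theta^2\sum_j\psi_j(\zeta)\mathbf V_{\zeta_j}(\xi_i(w))+O(\sqrt\eta).
\]
Let $1-|w|\ge\eta/q$. Since $|e_i|\le C|w|^D$, the terms with $A$ and $B$ are $O(\eta)$, and $\theta h_i=O(\sqrt\eta)$. So, up to $O(\sqrt\eta)$,
\[
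\mathbf v_i(w)=(1-\theta^2)\mathbf G(\xi_i(w))+\theta^2\tilde{\mathbf v}(w)=(1-\theta^2)\mathbf G(\xi_i(w))+\theta^2\mathbf V_w(\xi_i(w)).
\]
In both cases $\mathbf v_i(w)$ is within $C\sqrt\eta$ of $\mathcal K_{\xi_i(w)}(t)$. The last formula also gives $|v_0-v|\le C\sqrt\eta$ for $|w|\le\frac12$. It remains to take $\eta$ small.
\end{proof}

\subsection{Proof of Theorem \ref{tree}}
Let $\Gamma(k,L)$ be the largest of the numbers $N^*(2^{-k-L})$ over both cases, all $m\le k$ and all $\delta\in\{1,\frac12,\dots,\frac1k\}$. We may assume that $1/\delta\in\N$ and $n\ge\max(m,1/\delta)$.

For each nonempty $I$, Lemma \ref{two} lifts the pair $f_{I'},f_I$ to maps $\Di\to X$ that are congruent modulo $w^{N_I}$. By Lemma \ref{tube}(1), the notion of a $t$-section on a given sheet does not depend on the lift. On the sheet $\emptyset$, the composition of $\mathbf G$ with any lift is a $0$-section, by (3) with $\theta=0$.

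For $k=n,n+1,\dots$ apply Lemma \ref{step}, with $\eps=2^{-k-L_k}$, to all pairs of sheets $I$ and $I\cup\{k+1\}$, where $I\subset[k]\setminus[n]$. This step creates a section on the second sheet and modifies the one on the first. The modification changes the Taylor polynomials of $v_I$ of degree $<L_k$ by at most $2^{-k}$ on $\bar\Di$.

By Vitali's theorem we obtain uniformly bounded limits $v_I$. By Lemma \ref{tube}(2), they satisfy $|f\cdot v-1|\le C2^{-n}$ in case (a), and $|v-\ell|\le C|f|+C2^{-n}$ in case (b). The Taylor polynomial $D_I$ of $v_I-v_{I'}$ of degree $<N_I$ has norm at most $4\cdot2^{-\max I}$. Subtract $D_I+D_{I'}+D_{I''}+\cdots$ from $v_I$. This changes $v$ by at most $4\cdot2^{-n}$ and makes all the congruences exact. The theorem follows for large $n$. \qed

\section{Construction of the Domain}
\subsection{Auxiliary Results}
Put
\[
\alpha_k=10^{-k-2},\quad\beta_k=\alpha_1\cdots\alpha_k\ \ (\beta_0=1),\quad a_k=\exp\bigl((k+100d)^3\bigr),\quad b_k=a_k/\beta_k.
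\]
Since $\log(a_k^2/a_{k+d})\ge\frac12(k+100d)^3$ and $\log(1/\beta_k)\le7k^2$, we have
\begin{equation}\label{ab}
b_{k+d}\le\beta_{k+d}^3a_k^2.
\end{equation}
Choose integers $M_k$ with $(1-\beta_{k-1}/2)^{M_k}\le\beta_k^3$. We shall take
\begin{equation}\label{N}
N_{k+1}>(M_{k+1}+2)L_k,\qquad N_{k+1}\ge\Gamma(k,L_k).
\end{equation}
On $\Co^{d+1}$, with coordinates $(w,z_1,\dots,z_d)$, set $u_k=z_k$ for $k\le d$, set $P_0=1$, and define recursively
\begin{gather*}
t_k=\frac{u_k}{a_kw^{N_k}},\qquad P_k=\prod_{j\le k}(t_j+\alpha_j),\qquad Q_k=\sum_{i=0}^{M_k-1}(1-P_{k-1})^i,\\
q_k=a_kw^{N_k}Q_k,\qquad u_{k+d}=u_k(u_k-q_k).
\end{gather*}
By \eqref{N}, $u_k$ and $q_k$ are polynomials, and $w$ divides $q_k$. Let
\[
K_n=\{|w|\le1,\ |u_k|\le b_k\text{ for }k\le n+d\},\qquad K=\bigcap_nK_n,\qquad\Psi_n=(w,u_{n+1},\dots,u_{n+d}).
\]
Note that $K_n$, $\Psi_n$ and $Q_{n+1}$ depend only on $N_1,\dots,N_n$.

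In terms of $\chi_k=t_kP_{k-1}$ the recursion reads $P_k=\chi_k+\alpha_kP_{k-1}$ and
\begin{equation}\label{chi}
\chi_k\bigl(\chi_k-1+(1-P_{k-1})^{M_k}\bigr)=\frac{P_{k-1}^2u_{k+d}}{a_k^2w^{2N_k}}.
\end{equation}
Let $\Sigma=\{0,1\}^\N$, and identify each $I\in\mathscr F$ with its indicator sequence. A finite or infinite sequence $(\chi_k)$ is {\em $\sigma$-admissible} if $|\chi_k-\sigma_k|\le\beta_k^2$ for all $k$. In that case $P_k$ is within $\beta_k/500$ of $P_k^0=\beta_k(1+\sum_{j\le k}\sigma_j/\beta_j)\in[\beta_k,1.002]$. Therefore
\begin{equation}\label{P}
\beta_k/2\le|P_k|\le1.1,\qquad|1-P_k|\le1-\beta_k/2.
\end{equation}

\begin{Lm}\label{poly}
\begin{itemize}
\item[(a)] At each point of $K_n$ with $|w|=1$, the sequence $(\chi_1,\dots,\chi_n)$ is $\sigma$-admissible for some $\sigma$.
\item[(b)] On $K_n$ we have $|u_k|\le|q_k|+\beta_ka_k\le b_k/2$ for $k\le n$.
\item[(c)] A function holomorphic near $K_n$ attains its maximum modulus over $K_n$ at a point with $|w|=1$.
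\end{itemize}
\end{Lm}
\begin{proof}
(a) Suppose $(\chi_1,\dots,\chi_{k-1})$ is admissible. By \eqref{ab} and \eqref{P}, both $(1-P_{k-1})^{M_k}$ and the right side of \eqref{chi} have modulus at most $\beta_k^3$. So $\chi_k$ is within $4\beta_k^3$ of $0$ or $1$.

We prove (b) and (c) by induction, the case $n=0$ being clear. By (a) and (c) for $n-1$, we have $|q_n|\le2a_n/\beta_{n-1}=2\alpha_nb_n$ on $K_{n-1}$. On $K_n$ we have $|u_n|\le|q_n|+b_{n+d}^{1/2}$, which gives (b). For $p\in K_n$ with $|w(p)|<1$, consider the part of $K_n\cap\{|w|<1\}$ where $u_{n+j}=u_{n+j}(p)$ for $1\le j\le d$. By (b), it is a bounded closed analytic subset of $\Di\times\Co^d$, locally defined by $d$ equations. So it has no isolated points, and the maximum principle on it gives (c).
\end{proof}

\begin{Lm}\label{disks}
\begin{itemize}
\item[(a)] There are graphs $\phi_\sigma:\bar\Di\to K$ over the $w$-disk, continuous in $(\sigma,w)\in\Sigma\times\bar\Di$ and holomorphic in $w$, with $\phi_\sigma(0)=0$. The functions $\chi_k^\sigma=\chi_k\circ\phi_\sigma$ extend continuously to $\Sigma\times\bar\Di$ and form a $\sigma$-admissible sequence. If $I\subset[n]$, then $u_k\circ\phi_I=0$ for $k>n$. The set $S:=K\cap\{|w|=1\}$ is the union of the circles $\phi_\sigma(\T)$.
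\item[(b)] At the points of $K_n$ with $|w|=1$ and $|u_{n+1}|\le b_{n+1}/2$, the map $\Psi_n$ is a local coordinate system, in which $|u_{n+1}\,\partial Q_{n+1}/\partial u_{n+1}|<\frac12|Q_{n+1}|$.
\end{itemize}
\end{Lm}
\begin{proof}
(a) Write $\chi_k=\sigma_k+\beta_k^2x_k$, and substitute $u_j=a_jw^{N_j}\chi_j/P_{j-1}$ into \eqref{chi}. Since $\chi_k(\chi_k-1)=\beta_k^2x_k(\chi_k+\sigma_k-1)$, the system becomes $x=\Phi(x)$, where
\[
\Phi_k=\frac{P_{k-1}^2u_{k+d}\,a_k^{-2}w^{-2N_k}-\chi_k(1-P_{k-1})^{M_k}}{\beta_k^2(\chi_k+\sigma_k-1)}.
\]
Each $\Phi_k$ is holomorphic in $(w,x)$ and involves only finitely many $x_j$ and $\sigma_j$. By \eqref{ab}, \eqref{N} and \eqref{P}, for $|w|\le1$ the map $\Phi$ sends the closed unit ball of $\ell^\infty$ into the ball of radius $\frac1{100}$. By Cauchy's estimate it is a uniform contraction on the ball of radius $\frac12$. So the iterates of $0$ converge, uniformly in $(\sigma,w)$, to the unique fixed point. If $\sigma_k=0$ for $k>n$, all iterates have $x_k=0$ for $k>n$. The corresponding $u_k$ satisfy the recursion and $|u_k|\le b_k$. Put $\phi_\sigma(w)=(w,u_1,\dots,u_d)$. The last assertion follows from uniqueness and Lemma \ref{poly}(a).

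(b) Fix $w\in\T$ and apply the same argument to the first $n$ equations, treating $u_{n+j}$, $|u_{n+j}|<2b_{n+j}$, as parameters. We obtain a holomorphic right inverse of $z\mapsto(u_{n+1},\dots,u_{n+d})$ passing through the given point. Along it $|P_n^0Q_{n+1}-1|\le\frac1{100}$, and Cauchy's estimate gives the inequality.
\end{proof}

Since $(\chi_k)$ determines $\sigma$, the disks $\phi_\sigma(\bar\Di)$ meet only at $0$. Thus $S$ is homeomorphic to $\Sigma\times\T$, and the union $\Delta$ of these disks is homeomorphic to the cone over $S$.

\subsection{Choice of the Exponents}
\begin{Prop}\label{dom}
The $N_k$ can be chosen to satisfy \eqref{N} and the following conditions.
\begin{itemize}
\item[(a)] $K$ is the closure of a contractible Runge domain of holomorphy $\Omega$, which contains $\phi_I(\Di)$ for all $I\in\mathscr F$.
\item[(b)] $H^j(K,\Z)=0$ for $j\ge1$.
\item[(c)] $\sum_k\sup_{K\cap\{|w|\le r\}}|u_k|/a_k<\infty$ for every $r<1$.
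\end{itemize}
\end{Prop}
\begin{proof}
Let $r_n=(n+1)/(n+2)$. Together with the $N_k$ we choose numbers $\frac14=\gamma_0\ge\gamma_1\ge\dots>0$, and we put
\[
\Omega_n=\{p\in K_n:|w|<r_n,\ |u_{n+j}|<1-\gamma_n\text{ for }1\le j\le d\}.
\]
By Lemma \ref{poly}(b) this is an open polynomial polyhedron. We require:
\begin{itemize}
\item[$(A_n)$] every point of $K_n$ with $|w|\le r_n$ and $\max_{1\le j\le d}|u_{n+j}|\le1+\gamma_n$ is within $1/n$ of $\Omega_n$ (for $n\ge1$);
\item[$(B_n)$] $|q_{n+1}|\le\gamma_n$ on $K_0\cap\{|w|\le r_n\}$;
\item[$(C_n)$] there is a smooth vector field $X$ near $K_n$ with $Xw=-w$, such that $\re(Xu_{n+j}/u_{n+j})<0$ at the points of $K_n$ where $|u_{n+j}|\ge\frac12$, for $1\le j\le d$.
\end{itemize}
By a partition of unity, it suffices to find the vector in $(C_n)$ at each point separately. For $(C_0)$ take $X(p)=-p$.

Suppose $N_1,\dots,N_n$ are chosen and $(C_n)$ holds. By Lemma \ref{poly}(b), $\Psi_n$ maps the open polyhedron corresponding to $K_n$ properly into a polydisk. Hence it is an open map there, and compactness gives $(A_n)$ for small $\gamma_n$.

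Write $u=u_{n+1}$, $q=q_{n+1}$, $Q=Q_{n+1}$ and $N=N_{n+1}$. As $N\to\infty$, both $q$ and $dq$ tend to $0$ locally uniformly on $\{|w|<1\}$. This gives $(B_n)$ for large $N$. To obtain $(C_{n+1})$, fix $r<1$ such that the conclusions of Lemma \ref{disks}(b) hold on $K_n\cap\{|w|\ge r,\ |u|\le b_{n+1}/2\}$. On $\{|w|\le r\}$ the field from $(C_n)$ works for large $N$.

At a point of $K_{n+1}$ with $|w|\ge r$, take $Xw=-w$, $Xu_{n+j}=-u_{n+j}$ for $2\le j\le d$, and $Xu=\mu u$. Let $B=uQ^{-1}\partial Q/\partial u$, so $|B|<\frac12$. If $u(u-q)\ne0$, then
\[
\frac{X(u(u-q))}{u(u-q)}=\mu\,\frac{2u-q-qB}{u-q}+(N+O(1))\frac q{u-q}.
\]
If the coefficient of $\mu$ is nonzero, a suitable $\mu$ makes the real part negative. Otherwise $q/(u-q)=2/(B-1)$, and the real part is negative for all large $N$, uniformly in the point. This completes the choice.

Part (c) follows from the conditions $(B_n)$ and Lemma \ref{poly}(b). On $K_0\cap\{|w|\le r_n\}$ we have $|q_k|\le\gamma_n$ for all $k>n$. So $|u_k|<1-\gamma_n$ implies $|u_{k+d}|\le|u_k|$ there, and $\Omega_n\subset\Omega_{n+1}\subset K$. Thus $\Omega=\bigcup\Omega_n$ is pseudoconvex and Runge, and it contains each $\phi_I(\Di)$.

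On the same set, $|u_k|>1+\gamma_n$ implies $|u_{k+d}|-\gamma_n\ge(|u_k|-\gamma_n)^2$. This leads to doubly exponential growth, which is impossible on $K$. Hence the conditions $(A_n)$ give $K\setminus S\subset\bar\Omega$. Also $S\subset\bar\Omega$, by Lemma \ref{disks}(a).

The forward flow of the field in $(C_n)$ preserves $K_n$ and moves it into arbitrarily small neighbourhoods of $K_n\cap\{w=0\}$, which is a closed polydisk. By continuity of \v{C}ech cohomology, $H^j(K_n,\Z)=0$ for $j\ge1$, and (b) follows. The same flow moves each compact subset of $\Omega_n$, within $\Omega_n$, into a polydisk contained in $\Omega_n$. So $\Omega$ is connected and has trivial homotopy groups. Being a manifold, it is contractible.
\end{proof}

\section{Proof of Theorem \ref{str}}
\subsection{Structure of $H^\infty(\Omega)$}
Let $\mathcal L=H^\infty(\mathscr F\times\Di)$, and let $R:H^\infty(\Omega)\to\mathcal L$ be the restriction map $F\mapsto(F\circ\phi_I)_I$. For $f\in\mathcal B_0$ put $c_\emptyset=f_\emptyset$, $e_\emptyset=1$, and
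\[
c_I=\frac{f_I-f_{I'}}{w^{N_I}},\qquad e_I=\prod_{k\in I}\frac{u_k}{a_k}\prod_{k\notin I,\ k<\max I}\alpha_k,\qquad E_nf=\sum_{I\subset[n]}c_I(w)e_I.
\]
Since $\|c_I\|\le2\|f\|$, Proposition \ref{dom}(c) shows that $Ef=\lim E_nf$ exists locally uniformly on $K\setminus S$.

For sequences $\pi,\chi$ and $J\subset[k]$ let $\mu_k(J)=\prod_{j\in J}\pi_j\prod_{j\in[k]\setminus J}(1-\pi_j)$. For a bounded family of numbers $(f_J)$ define
\begin{equation}\label{La}
\begin{split}
\Lambda_n(\pi,\chi)f&=f_\emptyset+\sum_{k\le n}\chi_k\sum_{J\subset[k-1]}\mu_{k-1}(J)(f_{J\cup\{k\}}-f_J)\\
&=\sum_{J\subset[n]}\mu_n(J)f_J+\sum_{k\le n}(\chi_k-\pi_k)\sum_{J\subset[k-1]}\mu_{k-1}(J)(f_{J\cup\{k\}}-f_J).
\end{split}
\end{equation}
The second expression follows from the first by telescoping. It shows that $\Lambda_n(\sigma,\sigma)f=f_{\sigma\cap[n]}$, and that $\|\Lambda_n\|\le3e^2$ on the unit $\ell^1$-ball about $(\sigma,\sigma)$. By Cauchy's estimate, $\Lambda_n$ is $50$-Lipschitz on the concentric ball of radius $\frac12$.

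At a point with $w\ne0$ where $(\chi_1,\dots,\chi_n)$ is $\sigma$-admissible, put $\pi_k=\chi_k/P_k=t_k/(t_k+\alpha_k)$. Then $1-\pi_k=\alpha_kP_{k-1}/P_k$, and \eqref{P} gives $|\pi_k-\sigma_k|\le2\alpha_k$. Moreover, $e_{J\cup\{k\}}=w^{N_{J\cup\{k\}}}\chi_k\mu_{k-1}(J)$ for $J\subset[k-1]$. Hence
\begin{equation}\label{EL}
E_nf=\Lambda_n(\pi,\chi)f(w),\qquad\|\Lambda_n(\pi,\chi)-\Lambda_n(\sigma,\sigma)\|\le\tfrac14.
\end{equation}
Apply Lemma \ref{poly}(a),(c) to $E_n$ of the dilated family $(f_I(sw))$, and let $s\to1$. This gives $|Ef|\le\frac54\|f\|$, so $Ef\in H^\infty(\Omega)$.

Let $\pi^I$ be the sequence $\pi$ on the disk $\phi_I$. Define $T:\mathcal L\to\mathcal L$ by
\[
(Tf)_I(w)=\Lambda_n(\pi^I(w),\chi^I(w))f(w)\qquad\text{for any }n\text{ with }I\subset[n].
\]
Then $\|T-1\|\le\frac14$, and $RE=T$ on $\mathcal B_0$.

\begin{Prop}\label{iso}
$E$ maps $\mathcal B_0$ onto $H^\infty(\Omega)$, and $R$ is an isometry onto $T\mathcal B_0$.
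\end{Prop}
\begin{proof}
Let $F\in H^\infty(\Omega)$ and $f=T^{-1}RF$, and fix $n,l\in\N$. For $w=0$ we have $u_{j+id}=z_j^{2^i}$. So the $e_I$, $I\subset[n]$, span the ring of holomorphic germs at $0$ modulo the ideal $(w,u_{n+1},\dots,u_{n+d})$. Iterating, we find polynomials $c_I(w)$ with
\[
F\equiv\sum_{I\subset[n]}c_Ie_I\mod(w^{L_n+l},u_{n+1},\dots,u_{n+d}).
\]
The sum equals $Eg$, where $g\in\mathcal B_0$ has the coefficients $c_I$ for $I\subset[n]$ and $0$ otherwise. Thus $T(f-g)$ lies in the closed subspace of families that are divisible by $w^{L_n+l}$ on all sheets $I\subset[n]$. This subspace is invariant under $T$, and hence under $T^{-1}$ by the Neumann series. So $f_I\equiv g_I\ (w^{L_n+l})$ for $I\subset[n]$. As $n$ is arbitrary, $f\in\mathcal B_0$.

If $RF=0$, the same congruence shows that $w^l$ divides each $c_I$. Then the germ of $F$ lies in $(w^l,u_{n+1},\dots,u_{n+d})$ for all $n$ and $l$. The order of $u_k$ at $0$ tends to infinity, so $F=0$. Thus $R$ is injective, and in general $F=Ef$. It follows that $\|F\|\le2\|RF\|$. Applying this to powers of $F$ gives $\|F\|=\|RF\|$.
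\end{proof}

We identify $H^\infty(\Omega)$ with $\mathcal H=T\mathcal B_0$. Let $\mathcal A_n\subset\mathcal L$ be the algebra of those $f$ for which $(f_{\tau\cup I})_{I\cap[n]=\emptyset}\in\mathcal B_n$ for every $\tau\subset[n]$. It is a product of $2^n$ copies of $\mathcal B_n$, and
\[
w^{L_n}\mathcal A_n\subset\mathcal B_0\subset\mathcal A_n\subset\mathcal A_{n+1}.
\]
Define $T_n$ in the same way as $T$, but replace $(\pi_k^I,\chi_k^I)$ by $(\pi_k^{I\cap[n]},\chi_k^{I\cap[n]})$ for $k\le n$, and by $(1_I(k),1_I(k))$ for $k>n$. Then $\|T_n-1\|\le\frac14$. The change in the $k$-th pair is $O(\alpha_k)$, and for fixed $k$ it tends to $0$ uniformly, by Lemma \ref{disks}(a). Hence
\[
\omega_n:=\|T-T_n\|\to0.
\]
By \eqref{La}, for $\tau\subset[n]$ and $I\cap[n]=\emptyset$,
\begin{equation}\label{Tn}
(T_nf)_{\tau\cup I}=\sum_{J\subset[n]}(c_{\tau J}f_{J\cup I}+c'_{\tau J}f_J),
\end{equation}
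with coefficients in $H^\infty$ independent of $I$. So $T_n$ and $T_n^{-1}$ preserve $\mathcal A_n$. Taking $f=T_nT^{-1}F$ and $G=T(w^{L_n}T_n^{-1}g)$, we obtain two properties.
\begin{itemize}
\item[(I)] For $F\in\mathcal H$ there is $f\in\mathcal A_n$ with $\|F-f\|\le2\omega_n\|F\|$.
\item[(II)] For $g\in\mathcal A_n$ there is $G\in\mathcal H$ with $\|G-w^{L_n}g\|\le2\omega_n\|g\|$.
\end{itemize}

\subsection{Proof of Parts (a) and (b)}
Write $\M=\M(\mathcal H)$. Since $|\varphi(u_k)|\le b_k$ for $\varphi\in\M$, and $\bar\Omega=K$, we have $\Pi(\M)=K$ and $Y=\{\varphi:|\varphi(w)|=1\}$.

(a) Let $|\varphi(w)|<1$ and $F=Ef$. Then $F-E_nf=Ef^n$, where $f^n_I=f_I-f_{I\cap[n]}$. By \eqref{Tn}, the family $h=T_nf^n\in\mathcal A_n$ vanishes on the sheets $J\subset[n]$. So every $h_I$ is divisible by $w^{N_{n+1}}$. Factoring $h_I^2-h_{I'}^2$, we see that $h^2/w^{N_{n+1}}\in\mathcal A_n$. By (II), there is a bounded sequence $G_n\in\mathcal H$ with
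\[
\|(F-E_nf)^2-w^{N_{n+1}-L_n}G_n\|\le C\omega_n.
\]
Hence $\varphi(F-E_nf)\to0$. For $c\in H^\infty$ we have $\varphi(c)=c(\varphi(w))$, so $\varphi(E_nf)=E_nf(\Pi\varphi)$. Thus $\varphi(F)=Ef(\Pi\varphi)$. The proper map $\Pi:\M\setminus Y\to K\setminus S$ is therefore a bijection, and so a homeomorphism.

(b) Embed $\mathcal T=\mathscr F\times(\Di\setminus\{0\})$ in $\Omega$ by the maps $\phi_I$, and let $Z$ be its closure in $\M$. Suppose $\varphi\in Y\setminus Z$. Then there are $F\in\mathcal H^m$ and $\delta>0$ with $\varphi(F)=0$ and $2\delta\le|F|\le\frac12$ on $\mathcal T$. For large $n$ apply (I), then Theorem \ref{tree}(a), then (II). We get $G\in\mathcal H^m$ with
\[
\|F\cdot G-w^{L_n}\|\le\tfrac14+C\omega_n<1.
\]
This contradicts $|\varphi(w)|=1$. Hence $Y\subset Z$, and so $Z=\Pi^{-1}(\Delta)$. \qed

\subsection{Continuous Functions on $Z$}\label{cont}
Write $w=e^{i\zeta}$ with $\zeta=\vartheta+iy$, and denote points of $\mathcal T$ by $(b,y)$, where $b=(I,\vartheta)$. We call $y$ the height and $b$ the base of the point. For $I\ne J$ put $\nu(I,J)=1/N_k$, where $k=\min(I\triangle J)$; this is an ultrametric. The distance $|b-b'|$ between two bases is the maximum of $\nu$ and the angular distance.

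If $f\in\mathcal A_n$ and $I\cap[n]=J\cap[n]$, then $f_I-f_J$ is divisible by $e^{i\zeta/\nu}$, where $\nu=\nu(I,J)$. So for such sheets
\begin{equation}\label{est}
|f_I-f_J|\le Ce^{-y/\nu},\qquad\Bigl|\int_\alpha^\beta(f_I-f_J)\,d\vartheta\Bigr|\le C\nu,\qquad|f(b,y)-f(b',y)|\le\frac{C|b-b'|}y.
\end{equation}
The integral is taken over boundary values, and is estimated by moving the contour to two vertical rays.

By (II) and the inclusions $\mathcal A_n\subset\mathcal A_{n+1}$, every $f\in\mathcal A_n$ has a limit along $\mathcal T$ at each point of $Y$. By \eqref{est}, it also extends continuously to $\Sigma\times\Di$. Let $\mathcal A$ be the algebra of those $f\in\bigcup\mathcal A_n$ for which $f_I(0)$ does not depend on $I$. Then $\mathcal A\subset C(Z)$. By (I), after adjusting the values at $0$, every $F\in\mathcal H$ is a uniform limit on $Z$ of elements of $\mathcal A$. So $\mathcal A$ separates the points of $Z$.

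Fix a tuple $f$ of elements of $\mathcal A\cap\mathcal A_n$, one of which is $w$. A {\em $\delta$-path} is a path along which $\zeta$ is continuous and the sheet changes finitely often, a change from $I$ to $J$ at height $y$ being allowed if $\nu(I,J)\le\delta y$. Thus any two sheets used by a $\delta$-path of maximal height $y^*$ satisfy $\nu\le\delta y^*$. For $c\in f(Y)$, the set $\{p\in\mathcal T:|f(p)-c|<\delta\}$ splits into classes of points joined by $\delta$-paths within it. We call them {\em $\delta$-components with centre $c$}.

We always take $\delta$ small. Since $w$ is among the entries of $f$, the heights in a component and the diameter of its base are $O(\delta)$. So \eqref{est} applies to all the sheets that are compared below.

\begin{Lm}\label{const}
Let $\varphi\in Y$. If a function takes finitely many values and is constant on each $\delta$-component with centre $f(\varphi)$, then it is constant on the part of $\mathcal T$ in some neighbourhood of $\varphi$.
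\end{Lm}
\begin{proof}
We may assume the values are $0$ and $1$. By \eqref{N}, $N_I\le2N_{\max I}$, so $|w|^{N_I}<e^{-2/\delta}$ implies $1/N_{\max I}\le\delta y$. Hence, for every $n'\ge n$, the function defines a $\delta'$-labelling for a fixed small multiple of $f-f(\varphi)$ on each factor of $\mathcal A_{n'}$, with $\delta'$ independent of $n'$. For large $n'$, Theorem \ref{tree}(b) gives $v\in\mathcal A_{n'}$ which differs from it by at most $\frac13$ near $\varphi$. But $v$ has a limit at $\varphi$.
\end{proof}

For a component $U$ and $0<\eps<1$, let $y_U$ be the larger of the supremum of the heights in $U$ and $\eps^{-1}$ times the diameter of the base of $U$.

\begin{Lm}\label{comp}
Given $\eps$, the following holds for all small $\delta$. If $U$ is a $\delta$-component with centre $c$ and $(b,y)\in U$, then $|f(b,y')-c|\le\eps$ for $y\le y'\le y_U$.
\end{Lm}
\begin{proof}
Suppose this fails along a sequence $\delta\to0$, at $b=(I,\vartheta)$ and heights $y\le y'$. Put $u=f-c$. By the Schwarz lemma, $y'/y$ stays away from $1$. By the definition of $y_U$, some $\delta$-path in $U$ starting at $(b,y)$ reaches either the height $(y+y')/2$ or the horizontal displacement $\eps y'/3$. (Changes of sheet below the height $y'$ move the base by at most $\delta y'$.) Stop the path when this first happens. Its hyperbolic diameter is then bounded below.

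Each point $(J,\zeta)$ of the path lies on a subpath of fixed small hyperbolic diameter, on which $u_J=o(1)$ by \eqref{est}. By Montel's theorem and the identity theorem, $u_J(\re\zeta+z\im\zeta)\to0$ locally uniformly in $\{\im z>0\}$, and uniformly in the choice of the point. If the path ends at the height $(y+y')/2$, this and \eqref{est} give $u_I(\vartheta+iy')\to0$, a contradiction.

So the path crosses an interval of length $\eps y'/3$ with endpoint $\vartheta$. The primitives of the rescaled functions are uniformly Lipschitz up to the real axis. Hence there is $\eta=o(1)$ such that, at each point $(J,\zeta)$ of the path,
\[
\Bigl|\int_\alpha^\beta u_J\Bigr|\le\eta\im\zeta\qquad\text{if }|\alpha-\re\zeta|,\ |\beta-\re\zeta|\le\im\zeta.
\]
By \eqref{est}, we may also assume that exchanging two sheets of a subpath of maximal height $y^*$ changes the integral over any interval by at most $\eta y^*$.

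We claim that if such a subpath has horizontal range $[\alpha,\beta]$, then for each of its sheets $J$,
\[
\Bigl|\int_\alpha^\beta u_J\Bigr|\le\max\bigl(8\eta(\beta-\alpha),\,2\eta y^*\bigr).
\]
If $\beta-\alpha\le y^*$, use the highest point of the subpath. Otherwise, remove from $[\alpha,\beta]$ the points within $y^*$ of the real part of the highest point. The removed interval has length at least $y^*$ and contributes at most $2\eta y^*$. At most two intervals remain, and each is the range of a smaller subpath. By induction, one of length $l$ contributes at most $8\eta l+3\eta y^*$, including the change of sheet. The total is at most $8\eta(\beta-\alpha)$. The induction terminates because the heights along the path are bounded below.

By the claim, the integrals of $u_I$ over all subintervals of the crossed interval are uniformly $o(y')$. So every limit of the functions $u_I(\vartheta+y'z)$ has zero boundary values on an interval, and vanishes identically. This contradicts $|u_I(\vartheta+iy')|>\eps$.
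\end{proof}

Fix $r>0$. For a base $b$ put $\gamma_b(s)=f(b,e^{-s})$, $s\in\mathbb R$, so that $|\dot\gamma_b|\le C_0$ for some constant $C_0$. We replace $\gamma_b$ by a curve $\tilde\gamma_b$ that ignores small oscillations. It equals $f|_{w=0}$ for $s\ll0$ and solves
\[
\dot{\tilde\gamma}_b=\frac{C_0}r\,\Xi(\gamma_b-\tilde\gamma_b),\qquad\Xi(x)=(1-r/|x|)_+\,x.
\]
Then $|\gamma_b-\tilde\gamma_b|\le2r$ and $|\dot{\tilde\gamma}_b|\le C_0$. Let $\eps$ be small, let $U$ and $c$ be as in Lemma \ref{comp}, and put $s_U=-\log y_U$. With constants depending only on $f$ and $r$, the following hold for $(b,y)\in U$.
\begin{itemize}
\item[(III)] If $|b-b'|\le6\eps y_U$, then for $s\le s_U$,
\[
|\gamma_b-\gamma_{b'}|+|\tilde\gamma_b-\tilde\gamma_{b'}|+|\dot{\tilde\gamma}_b-\dot{\tilde\gamma}_{b'}|\le C\eps e^{s-s_U}.
\]
\item[(IV)] The arc $\tilde\gamma_b|_{[s_U,-\log y]}$ has length at most $3r$, and the cone over it with vertex $c$ has area at most $C\eps$.
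\end{itemize}
Indeed, $\Xi$ is $1$-Lipschitz and is the gradient of a convex function. So $\frac d{ds}|\tilde\gamma_b-\tilde\gamma_{b'}|\le\frac{C_0}r|\gamma_b-\gamma_{b'}|$, and (III) follows from \eqref{est}. On the interval in (IV) we have $|\gamma_b-c|\le\eps$. The point $\tilde\gamma_b$ starts within $2r+\eps$ of $c$, and moves only while $|\tilde\gamma_b-\gamma_b|>r$. Its velocity then makes an angle $O(\eps)$ with the direction to $c$. This gives (IV).

\subsection{Proof of Part (c)}
Since $\mathcal A$ separates points, it suffices to find, for all $f$ and $r$, a finite open cover of $Y$ of order at most $3$ such that $f$ oscillates by at most $100r$ on each member.

Let $H(b,y)$ be the length of $\tilde\gamma_b$ up to the time $-\log y$. Then
\begin{equation}\label{H}
|f(b,y)-f(b,y')|\le|H(b,y)-H(b,y')|+4r.
\end{equation}
For small $\eps$, (III) and (IV) show that $H$ oscillates by at most $8r$ on each $\delta$-component.

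For $i=0,1,2$, an {\em $i$-layer} is a set $\{9r(3j+i)\le H<9r(3j+i+3)\}\subset\mathcal T$, $j\in\Z$. An {\em $i$-cube} of size $l=2\pi2^{-j}$ is the product of a closed $\nu$-ball of radius $l$ and a half-open dyadic arc of length $l$ rotated by $2\pi i/3$. Two $i$-cubes are nested or disjoint. Endpoints of arcs of the same size $l$ and different $i$ are at least $l/3$ apart.

Let $U$ be a $\delta$-component. For at least two values of $i$ it lies in an $i$-layer. For at least two values of $i$ its base lies in an $i$-cube of size $l\in(3\eps y_U,6\eps y_U]$. Choose an $i$ with both properties, and denote the layer and the cube by $\mathcal N_U$ and $Q_U$. If $(b',y')\in\mathcal N_U$ and $b'\in Q_U$, then $|H(b',y')-H(b',y_U)|\le32r$ by (III) and (IV). So \eqref{H}, (III) and Lemma \ref{comp} show that $f(b',y')$ is within $40r$ of the centre of $U$.

For each $i$ and each $i$-layer $\mathcal N$, take the maximal cubes $Q$ among those $Q_U$ chosen with this $i$ and this layer, and form the sets $\{(b,y)\in\mathcal N:b\in Q\}$. For fixed $i$ all these sets are disjoint. Every $\delta$-component lies in one of them, for some $i$. Using a finite $r$-net $\{a\}$ of $f(Y)$, unite them into finitely many sets $W_{i,a}$, disjoint for fixed $i$, with $|f-a|\le41r$ on $W_{i,a}$.

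The open sets $Z\setminus\overline{\mathcal T\setminus W_{i,a}}$ have the same two properties, because $\mathcal T$ is dense in $Z$. They also cover $Y$. Indeed, given $\varphi\in Y$, assign to each $\delta$-component with centre $f(\varphi)$ a pair $(i,a)$ such that $W_{i,a}$ contains it, and apply Lemma \ref{const}. \qed

\section{Proofs of Theorem \ref{main} and Corollary \ref{cor}}
\subsection{Proof of Theorem \ref{main}}
The geometric properties of $\Omega$ are contained in Proposition \ref{dom}, and (c) follows from Theorem \ref{str}(a),(b).

We use the following fact \cite[Ch.\,2, Thm.\,9-11]{N}: a compact Hausdorff space has dimension at most $k$ if this is true of some closed subset and of every compact subset of its complement. With the closed subset $Y$, Theorem \ref{str} gives $\dim\M\le2d+2$ and $\dim Z\le2$. Since $\M$ contains a ball of real dimension $2d+2$, (a) follows.

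The map $\Pi:(\M,Z)\to(K,\Delta)$ is a relative homeomorphism of compact pairs. The set $K$ is connected and acyclic by Proposition \ref{dom}, and $\Delta$ is a cone. So all the groups $H^j(\M,Z;\Z)$ vanish, and $H^j(\M,\Z)\cong H^j(Z,\Z)$. As $\dim Z\le2$, it remains to show that $H^2(Z,\Z)=0$, that is, that every complex line bundle on $Z$ is trivial.

Such a bundle is the range of a continuous field of orthogonal projections. By the Stone--Weierstrass theorem, this field is uniformly close to a Hermitian matrix polynomial in $f$ and $\bar f$, for some tuple $f$ as in Section \ref{cont}. Hence the bundle is isomorphic to $f^*L$, where $L$ is a smooth Hermitian line bundle on the $5r$-neighbourhood of $f(Z)$ for some $r>0$. Fix a unitary connection on $L$ and a unit vector over $f|_{w=0}$.

For $p=(b,y)$, let $\Gamma_p$ be the curve $\tilde\gamma_b$ up to the time $-\log y$, followed by the segment to $f(p)$. Let $\mathfrak s(p)$ be the parallel transport of the fixed vector along $\Gamma_p$. This definition makes sense on all the disks $\phi_\sigma(\Di)$, and gives a continuous unit section over $Z\setminus Y$.

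Let $\varphi\in Y$ and $c=f(\varphi)$. Trivialize $L$ near $c$ by transport along segments from $c$. Let $p=(b,y)$ and $p'=(b',y')$ lie in one $\delta$-component $U$ with centre $c$, where $\delta$ is as in Lemma \ref{comp}. The curves $\Gamma_p$ and $\Gamma_{p'}$, continued by segments to $c$, form a loop. It bounds a Lipschitz disk in the $4r$-neighbourhood of $f(Z)$, consisting of
\begin{itemize}
\item the ruled surface between $\tilde\gamma_b$ and $\tilde\gamma_{b'}$ for $s\le s_U$;
\item the two cones in (IV);
\item three triangles with vertex $c$, each having a side of length $O(\eps)$.
\end{itemize}
By (III) and (IV), this disk has area $O(\eps)$. By Stokes' theorem, the holonomy around the loop is $1+O(\eps)$.

Thus $\mathfrak s$ oscillates by $O(\eps)$ on each $\delta$-component with centre $c$. So it is within $O(\eps)$ of a function with finitely many values that is constant on these components. By Lemma \ref{const}, its oscillation along $\mathcal T$ at $\varphi$ is $O(\eps)$. Since $\eps$ is arbitrary, $\mathfrak s$ has a limit along the dense set $\mathcal T$ at every point of $Z$. It therefore extends to a continuous unit section over $Z$, which proves (b). \qed

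\subsection{Proof of Corollary \ref{cor}}
By Theorem \ref{main}(b) and the universal coefficient theorem, $H^j(\M,G)=0$ for $j\ge2$ and every finitely generated abelian group $G$. Since $\dim\M<\infty$, obstruction theory \cite{Hu} shows that every map from $\M$ to a simply connected compact manifold is null-homotopic. This applies to complex Grassmannians. Also $\M$ is connected, by (c). So every complex vector bundle on $\M$ is trivial. By the Novodvorskii--Taylor theorem \cite{Ta}, the Gelfand transform gives a bijection between isomorphism classes of finitely generated projective modules and of vector bundles. Hence $H^\infty(\Omega)$ is projective free.

The Bass stable rank of a commutative unital complex Banach algebra $A$ is at most $\lfloor\frac12\dim\M(A)\rfloor+1$, see \cite{CS}. This gives the stated bound.

Finally, suppose the $k$-minors of a $k\times l$ matrix satisfy the corona condition. By Theorem \ref{main}(c) they generate the unit ideal, so the matrix is right invertible. Its rows are therefore a basis of a direct summand of $H^\infty(\Omega)^l$. A complementary summand is projective, hence free of rank $l-k$. Append a basis of it as new rows, and divide the last row by the determinant. \qed

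\end{document}
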